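\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gb}{\bar{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Grass}{\mathrm{Grass}}

\begin{document}
\title[Plane curves of all but five degrees]{Rationality of the moduli spaces of plane curves of all but five degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of plane curves of degree $d$ is rational for every $d\notin\{6,8,18,24,48\}$ (Theorem \ref{tMain}), in particular for every odd $d$. This settles ten of the fifteen degrees left open by B\"ohning, Graf v.~Bothmer and Kr\"oker, including $12$ and $15$, where the centre of $\mathrm{SL}_3(\CC)$ acts trivially. We use a form of the double bundle method without a dominance hypothesis (Proposition \ref{pFibration}), and a passage from ternary forms to skew-symmetric matrices of conics (Lemma \ref{lPfaffian}). The ten new cases need no computer calculation.
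\end{abstract}
\maketitle

\section{Introduction}

The moduli space of binary forms of degree $d$ is rational for every $d$, by work of Katsylo and Bogomolov, cf.\ \cite{Bo-Ka}. Now let $G:=\mathrm{SL}_3(\CC)$ and consider the moduli space of plane curves
\[
C(d):=\PP(\mathrm{Sym}^d\CC^3)/G .
\]
Its rationality has been established in the following cases.
\begin{itemize}
\item Shepherd-Barron \cite{Shep} treated $d\equiv 1 \pmod 4$, and $d\equiv 1\pmod 9$ with $d\ge 19$. Katsylo treated large multiples of $3$ in \cite{Kat89}, and $d=4$ in \cite{Kat96}.
\item B\"ohning and Graf v.~Bothmer treated large degrees prime to $3$ in \cite{BvB2}. In \cite{BvB1} they gave an explicit Clebsch-Gordan formula for $G$ and used it for $d=34$.
\item The best result we know of in the literature is that of B\"ohning, Graf v.~Bothmer and Kr\"oker \cite{BvBK}: the space $C(d)$ is rational unless $d$ is one of
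\begin{equation}\label{fList}
6,\ 7,\ 8,\ 11,\ 12,\ 14,\ 15,\ 16,\ 18,\ 20,\ 23,\ 24,\ 26,\ 32,\ 48 .
\end{equation}
\end{itemize}
In this article we prove rationality for
\[
d=7,\ 11,\ 12,\ 14,\ 15,\ 16,\ 20,\ 23,\ 26,\ 32 .
\]
The degrees $6,8,18,24,48$ remain undecided, see Remark \ref{rOpen}.

Section 2 contains a criterion for rationality. In the double bundle method (\cite{Bo-Ka}, \cite[Proposition 5.2]{BvB1}) one maps a representation dominantly and with linear fibres to a Grassmannian, whose quotient must be stably rational of small level. For representations of $\mathrm{PGL}_3(\CC)$ we show that the base can be an arbitrary variety with an almost free action, and that fibres of dimension $10$ always suffice. The levels used for this group in \cite{BvB1} and \cite{BvBK} are $18$ and $19$. The gain is just enough for degree $12$, which we treat in section 3 with one of the Clebsch-Gordan maps of \cite{BvB1}.

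In section 4 we replace a form of degree $d\equiv 3\pmod 4$ by the Buchsbaum-Eisenbud matrix of its apolar ideal. This matrix is a familiar tool in the theory of power sums (\cite{I-K}, \cite{R-S}). The point here is that the two-form trick of \cite{Shep} can be applied to it. This gives the degrees $7$, $11$, $15$ and $23$.

Section 5 treats all $d\ge 14$ prime to $3$ at once, so it includes a proof by hand for degree $34$. We follow the method of covariants of \cite{Shep} and \cite{BvB2}, but the base of our fibration consists of pairs of a conic and a line. Its dimension is only $7$, which is why small degrees become accessible.

\section{Linear fibrations}

Let $E=\CC^3$, with basis $e_1,e_2,e_3$ and dual basis $x_1,x_2,x_3$, and put $\Gb:=\mathrm{PGL}(E)$. We write $S^aE$ for symmetric powers, and $V(a,b)\subset S^aE\otimes S^bE^\vee$ for the kernel of the contraction. Either of $S^dE$ and $S^dE^\vee$ may be used to define $C(d)$. Quotients are birational quotients in the sense of Rosenlicht, and $\sim$ denotes birational equivalence. An action is \emph{almost free} if a general point has trivial stabilizer.

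We use two standard tools for a linear algebraic group $\Gamma$.
\begin{itemize}
\item \emph{Slices.} If $X\dashrightarrow\Gamma/H$ is equivariant, with fibre $\Sigma$ over the base point, then $X/\Gamma\sim\Sigma/H$.
\item \emph{The no-name lemma} (\cite{Bo-Ka}, \cite[\S 4.3]{CGR}). If $\Gamma$ acts almost freely on an irreducible variety $X$, every $\Gamma$-linearized vector bundle $\mathcal{E}$ on $X$ has a basis of invariant rational sections. Thus $\mathcal{E}$ and its projective and Grassmann bundles are equivariantly birational to products, with trivial action on the fibre. The same holds for the affine bundle $t^{-1}(1)$, if $t:\mathcal{E}\to\mathcal{O}_X$ is an equivariant surjection. A surjection of representations is an affine bundle of this kind.
\end{itemize}

Fix a primitive cube root of unity $\omega$, and let $\Gb$ act by conjugation on
\[
Y:=\{(A,B)\in\GL(E)^2 \mid AB=\omega BA\} .
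\]
The proof of the next lemma adapts a well-known proof of Wedderburn's theorem that central simple algebras of degree $3$ are cyclic.

\begin{lemma}\label{lCyclic}
The variety $Y$ is irreducible, $\Gb$ acts freely on it, and $Y/\Gb$ is rational. If $\Gb$ acts almost freely on an irreducible variety $X$, then
\[
(X\times Y)/\Gb\sim X/\Gb\times\PP^{10}.
\]
\end{lemma}

\begin{proof}
The matrix $B$ permutes the eigenspaces of $A$ cyclically. So $(A,B)$ is conjugate to $(aA_0,bB_0)$, where $A_0=\mathrm{diag}(1,\omega,\omega^2)$ and $B_0$ is a cyclic permutation matrix. Such a pair generates $\mathrm{End}(E)$, and its orbit is determined by $(\det A,\det B)=(a^3,b^3)$. This proves the first sentence.

Let $K=\CC(X)^{\Gb}$, and let $\mathcal{A}$ be the $K$-algebra of equivariant rational maps $X\dashrightarrow\mathrm{End}(E)$. By the no-name lemma it is central simple of degree $3$. The generic fibre of $(X\times Y)/\Gb\dashrightarrow X/\Gb$ is the $K$-variety of pairs of units of $\mathcal{A}$ with $AB=\omega BA$. Under $(A,B)\mapsto A$ it dominates the cone
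\[
\mathrm{tr}\,A=\mathrm{tr}\,A^2=0 ,
\]
and the generic fibre is open in a vector space of dimension $3$. The cone is defined by a nondegenerate quadratic form in $8$ variables. This form is isotropic over a splitting field of $\mathcal{A}$ of degree $1$ or $3$. By Springer's theorem \cite{Spr}, a form which is isotropic over an extension of odd degree is isotropic. So the cone is $K$-rational of dimension $7$.
\end{proof}

\begin{proposition}\label{pFibration}
Let $V$ be a representation of $\Gb$, and let $\pi:\PP(V)\dashrightarrow X$ be a dominant equivariant map. Assume:
\begin{itemize}
\item a general fibre of $\pi$ is open in a linear subspace of dimension $r\ge 10$;
\item $\Gb$ acts almost freely on $X$.
\end{itemize}
Then $\PP(V)/\Gb$ is rational.
\end{proposition}

\begin{proof}
Over an invariant open subset of $X$ the fibres define a linearized subbundle of $X\times V$. The no-name lemma and Lemma \ref{lCyclic} give
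\[
\PP(V)/\Gb\sim X/\Gb\times\PP^r\sim(X\times Y)/\Gb\times\PP^{r-10}.
\]
Let $n=\dim X$. A general $\PP^n\subset\PP(V)$ meets a general fibre in exactly one point, so $\pi$ maps it birationally to $X$. By the no-name lemma, the values of the equivariant rational maps $Y\dashrightarrow V$ at a general point of $Y$ fill out $V$. We can therefore choose such maps $v_0,\dots,v_n$ so that $v_0(y),\dots,v_n(y)$ span a general $\PP^n$ for one, and hence for a general, $y\in Y$. Then
\[
\PP^n\times Y\dashrightarrow X\times Y,\qquad (t,y)\mapsto\Bigl(\pi\bigl(\textstyle\sum t_iv_i(y)\bigr),\,y\Bigr)
\]
is birational, and it is equivariant for the trivial action on $\PP^n$. So $(X\times Y)/\Gb\sim\PP^n\times Y/\Gb$ is rational.
\end{proof}

We also need a small slice. The pairs $([q],[\ell])$, with $q$ a nondegenerate quadratic form and $\ell\in E$ a non-isotropic vector, form a single $\Gb$-orbit. The stabilizer $H$ of such a pair is isomorphic to $\mathrm{O}_2(\CC)$. We regard it as a subgroup of $\mathrm{SO}(q)\subset G$.

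\begin{lemma}\label{lO2}
Let $M$ be a representation of $H$ in which the weights $0,1,2$ of $\mathrm{SO}_2(\CC)$ occur. Then $H$ acts almost freely on $\PP(M)$, and $\PP(M)/H$ is rational. In particular, $\Gb$ acts almost freely on $\PP(S^3E)\times\PP(S^2E)$ with rational quotient.
\end{lemma}

\begin{proof}
Divide by a coordinate of weight $0$ which is an eigenvector of $H$. This replaces $\PP(M)$ by a linear representation. Choose coordinates on it consisting of eigenvectors $c_i$ of weight $0$, and of pairs $a_j,b_j$ of weights $\pm n_j$ which are exchanged by a fixed reflection, with $n_1=1$ and $n_2=2$. The group $\mathrm{SO}_2(\CC)$ acts almost freely, and its field of invariants is freely generated by
\[
c_i,\qquad a_1b_1,\qquad a_jb_1^{n_j},\quad b_ja_1^{n_j}\quad(j\ge2).
\]
The reflection acts linearly and nontrivially on these generators. Diagonalizing it proves the first assertion.

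For the second, fix $q\in S^2E$. Under $\mathrm{SO}(q)$ we have $S^3E=\mathcal{H}\oplus E$, where $\mathcal{H}$ is the space of harmonic cubics. Projection to $\PP(E)$ gives the slice $\PP(\mathcal{H}\oplus\CC\ell)$ with group $H$, and $\mathcal{H}$ has the weights $-3,\dots,3$.
\end{proof}

\section{Plane curves of degree $12$}

Let $U=V(2,5)$ be the space of symmetric matrices $(u_{lm})$ of quintics in $x_1,x_2,x_3$ with $\sum_m\partial u_{lm}/\partial x_m=0$ for all $l$. Let $W\simeq V(1,7)$ be the space of triples $(w_l)$ of octics with $\sum x_lw_l=0$. Consider the equivariant map
\[
B:U\times W\to S^{12}E^\vee,\qquad B(u,w)=\sum_{l,m}u_{lm}\frac{\partial w_l}{\partial x_m}.
\]
Up to a scalar this is the map $\vartheta\circ\alpha$ of \cite[Theorem 3.1]{BvB1}. Each $f$ in $V:=(S^{12}E^\vee)^\vee$ gives a bilinear form $f\circ B$ on $U\times W$, and
\[
\dim U=81,\qquad\dim W=80,\qquad\dim V=91 .
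\]
We find the rank of a general $f\circ B$ by degeneration.

\begin{lemma}\label{lDegeneration}
Let $b_1,\dots,b_k$ be bilinear forms on $U^{(0)}\times W^{(0)}$. Let $U^{(i)}$ and $W^{(i)}$ be the left and right kernels of the restriction of $b_i$ to $U^{(i-1)}\times W^{(i-1)}$. If $W^{(k)}=0$, then there are linear combinations of the $b_i$ with zero right kernel, and $U^{(k)}$ is a limit of their left kernels.
\end{lemma}

\begin{proof}
Use induction on $k$, the case $k=1$ being clear. Let $b$ be a combination of $b_2,\dots,b_k$ whose restriction $D$ to $U^{(1)}\times W^{(1)}$ has zero right kernel. In suitable bases, the map $U^{(0)}\to (W^{(0)})^\vee$ defined by $b_1+tb$ has the matrix
\[
\begin{pmatrix} I+tA&tA'\\ tA''&tD\end{pmatrix}.
\]
Divide the lower rows by $t$ and let $t\to 0$. The limit is surjective with kernel $\ker D$. So $b_1+tb$ is surjective for small $t\ne0$, and its kernel tends to $\ker D$.
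\end{proof}

We now describe the weight spaces. For $\gamma\in\ZZ^3$ with sum $3$, the elements of $U_\gamma$ are $u_{lm}=s_{lm}x^\gamma x_lx_m$. Here $s$ is a symmetric matrix, $s_{lm}=0$ unless $x^\gamma x_lx_m$ is a polynomial, and
\begin{equation}\label{fDiv}
s_{ll}+\sum_m(\gamma_m+1)s_{lm}=0\qquad(l=1,2,3).
\end{equation}
Thus $\dim U_\gamma=3,2,1$ if the negative entries of $\gamma$ add up to $0,-1,-2$, and $U_\gamma=0$ otherwise.

For $\delta\in\ZZ_{\ge0}^3$ with sum $9$, the elements of $W_\delta$ are $w_l=c_lx^\delta/x_l$, where $\sum c_l=0$, and $c_l=0$ if $\delta_l=0$. There are $28$ weights with $\dim W_\delta=2$ and $24$ with $\dim W_\delta=1$.

Put $\mu=\gamma+\delta$ and $\one=(1,1,1)$. The coefficient of $x^\mu$ in $B(u,w)$ is $\sum_lc_l(\sum_m s_{lm}\delta_m-s_{ll})$. Adding (\ref{fDiv}) we get
\begin{equation}\label{fB}
B(u,w)=\bigl(c^{t}\,s\,(\mu+\one)\bigr)\,x^\mu .
\end{equation}
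The following matrices $s_\gamma$ define elements of $U_\gamma$:
\begin{align*}
s_{(1,1,1)}&=\begin{pmatrix}-4&3&3\\3&-4&3\\3&3&-4\end{pmatrix},&
s_{(2,1,0)}&=\begin{pmatrix}-4&10&-4\\10&-11&3\\-4&3&3\end{pmatrix},\\
s_{(3,0,0)}&=\begin{pmatrix}-2&5&5\\5&-23&26\\5&26&-23\end{pmatrix},&
s_{(4,0,-1)}&=\begin{pmatrix}0&0&1\\0&0&-4\\1&-4&-1\end{pmatrix},\\
s_{(5,0,-2)}&=\begin{pmatrix}0&0&0\\0&0&0\\0&0&1\end{pmatrix},&
s_{(5,-1,-1)}&=\begin{pmatrix}0&0&0\\0&0&1\\0&1&0\end{pmatrix}.
\end{align*}
For a permutation $\gamma$ of one of these six weights we define $s_\gamma$ by permuting rows and columns accordingly. This gives $25$ vectors in all.

\begin{lemma}\label{lRank}
For general $f\in V$ the form $f\circ B$ has rank $80$. The line spanned by $s_{(0,3,0)}$ is a limit of left kernels of such forms.
\end{lemma}

\begin{proof}
Let $b_\mu(u,w)$ be the coefficient of $x^\mu$ in $B(u,w)$. It pairs $U_\gamma$ only with $W_{\mu-\gamma}$. We apply Lemma \ref{lDegeneration} to eight such forms, so all kernels can be computed weight by weight.

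The first form has $\mu=(4,4,4)$. By (\ref{fB}) it is $5\,c^ts\one$. Write $a_1=s_{23}$, $a_2=s_{13}$, $a_3=s_{12}$, and eliminate diagonal entries by (\ref{fDiv}). Up to permutation the blocks are as follows.
{\small
\[
\begin{array}{c|c|c|c|c}
\gamma&\delta&\text{size}&s\one&\text{rank}\\ \hline
(1,1,1)&(3,3,3)&3\times2&\frac13(a_2+a_3,\ a_1+a_3,\ a_1+a_2)&2\\[2pt]
(2,1,0)&(2,3,4)&3\times2&(\frac34a_2+\frac12a_3,\ \frac23a_1,\ -\frac12a_2)&2\\[2pt]
(3,0,0)&(1,4,4)&3\times2&(\frac45(a_2+a_3),\ \frac12a_1-a_3,\ \frac12a_1-a_2)&2\\[2pt]
(2,2,-1)&(2,2,5)&2\times2&(a_2,\ a_1,\ -2a_1-2a_2)&2\\
(3,1,-1)&(1,3,5)&2\times2&(a_2,\ a_1,\ -a_1-3a_2)&2\\
(4,0,-1)&(0,4,5)&2\times1&(a_2,\ a_1,\ -4a_2)&1\\
(3,2,-2)&(1,2,6)&1\times2&(0,\ 0,\ s_{33})&1\\
(4,1,-2)&(0,3,6)&1\times1&(0,\ 0,\ s_{33})&1
\end{array}
\]}%
It follows that $U^{(1)}$ is spanned by the $25$ vectors $s_\gamma$. The space $W^{(1)}$ has dimension $24$. It is spanned by $W_{(7,1,1)}$, $W_{(7,2,0)}$, $W_{(8,1,0)}$, the vector $c=(0,1,-1)$ of $W_{(6,2,1)}$, and their permutations.

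The next table lists the other seven forms in order. For each it shows all pairs of weights with sum $\mu$ which are still present at that stage. A star means that the row also occurs with the indices $1$ and $2$ exchanged.
{\small
\[
\begin{array}{c|c|c|c|cl}
\mu&\delta&c&\gamma&c^ts_\gamma(\mu+\one)&\\ \hline
(6,6,0)&(6,2,1)&(0,1,-1)&(0,4,-1)&23&*\\
&(6,1,2)&(0,1,-1)&(0,5,-2)&-1&*\\
&(7,1,1)&\text{any}&(-1,5,-1)&c_1+7c_3&*\\
&(7,2,0)&(1,-1,0)&(-1,4,0)&-11&*\\
&(8,1,0)&(1,-1,0)&(-2,5,0)&7&*\\ \hline
(2,2,8)&(2,1,6)&(1,-1,0)&(0,1,2)&-84&*\\
&(2,0,7)&(1,0,-1)&(0,2,1)&84&*\\
&(1,0,8)&(1,0,-1)&(1,2,0)&0&*\\
&(1,1,7)&\text{any}&(1,1,1)&-42c_3&\\ \hline
(6,0,6)&(7,1,1)&(7,-6,-1)&(-1,-1,5)&-35&\\
&(7,0,2)&(1,0,-1)&(-1,0,4)&-11&\\
&(8,0,1)&(1,0,-1)&(-2,0,5)&7&\\ \hline
(0,6,6)&(0,7,2)&(0,1,-1)&(0,-1,4)&-11&\\
&(0,8,1)&(0,1,-1)&(0,-2,5)&7&\\ \hline
(3,1,8)&(1,0,8)&(1,0,-1)&(2,1,0)&-49&\\
&(0,1,8)&(0,1,-1)&(3,0,0)&343&\\ \hline
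(1,7,4)&(1,7,1)&(-6,7,-1)&(0,0,3)&-1911&\\ \hline
(2,3,7)&(1,1,7)&(1,-1,0)&(1,2,0)&49&
\end{array}
\]}%
Each nonzero entry removes the vector $s_\gamma$ and one dimension of $W_\delta$. The ranks are $10,5,3,2,2,1,1$, with sum $24$. Hence $W^{(8)}=0$, and the only $s_\gamma$ left is $s_{(0,3,0)}$.
\end{proof}

For the next lemma, recall the branching rule: under the block subgroup $\GL_2(\CC)\subset G$, the module $V(a,b)$ is a sum of irreducible modules of dimensions $i+j+1$, where $0\le i\le a$ and $0\le j\le b$. On each of them the eigenvalues of $\mathrm{diag}(t_1,t_2,t_3)$ form a geometric progression with ratio $t_1/t_2$.

\begin{lemma}\label{lStabilizers}
The points of $\PP(U)$ with nontrivial stabilizer in $\Gb$ form a constructible set of dimension at most $45$.
\end{lemma}

\begin{proof}
The set is the image of $\{(g,x)\mid g\ne1,\ gx=x\}$, so it is constructible. A nontrivial stabilizer contains an element $g\neq 1$ which is unipotent or of prime order. There are countably many conjugacy classes of such $g$, so it suffices to bound the contribution of each class. Each has dimension at most $6$, and $U$ has $18$ summands under $\GL_2(\CC)$.

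A transvection fixes a subspace of dimension $18$, and by semicontinuity a regular unipotent element fixes no more. If $g$ has odd prime order, we may assume that it is diagonal with $t_1/t_2$ of order at least $3$. Its eigenspaces then have dimension at most $(81+2\cdot18)/3=39$. These classes contribute at most $38+6$. The involution $\mathrm{diag}(-1,-1,1)$ has eigenspaces of dimensions $39$ and $42$, and its class has dimension $4$. It contributes at most $41+4$.
\end{proof}

\begin{theorem}\label{t12}
The space $C(12)$ is rational.
\end{theorem}

\begin{proof}
By Lemma \ref{lRank}, the left kernel of $f\circ B$ defines an equivariant map $\pi:\PP(V)\dashrightarrow\PP(U)$. Let $X$ be the closure of its image, and put $\rho(u)=\dim B(u,W)\le80$. The fibre over a general $[u]\in X$ is open in the projectivized annihilator of $B(u,W)$. So it is linear of dimension $90-\rho(u)\ge10$, and $\dim X=\rho(u)$.

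Since $X$ is invariant, Lemma \ref{lRank} shows that it contains the point $[u_0]$ given by $s_{(3,0,0)}$. By (\ref{fB}), the coefficient of $B(u_0,w)$ for $w\in W_\delta$ is
\[
49(\delta_3-\delta_2)\ \text{ if }c=(0,1,-1),\qquad
-7(\delta_1-4\delta_2+3\delta_3+3)\ \text{ if }c=(1,-1,0).
\]
The first number is nonzero if $\delta_1=0$, as $9$ is odd. If $\delta_3=0$, the second is $-7(12-5\delta_2)\neq0$. The case $\delta_2=0$ is symmetric to this one. If all $\delta_l>0$, both numbers vanish only for $\delta=(1,4,4)$. Thus $B(u_0,W_\delta)\ne0$ for $51$ of the $52$ weights, and $\rho(u_0)=51$.

By semicontinuity $\dim X\ge51$. So $\Gb$ acts almost freely on $X$ by Lemma \ref{lStabilizers}, and Proposition \ref{pFibration} applies.
\end{proof}

\section{Skew-symmetric matrices of conics}

Let $F$ be a vector space of odd dimension $m\ge5$, and put
\[
d=2m-3,\qquad n=m-3,\qquad R=S^2E\otimes\Lambda^2F .
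\]
We view $A\in R$ as a skew-symmetric matrix of quadrics in $S=\mathrm{Sym}(E)$.

\begin{lemma}\label{lPfaffian}
One has $C(d)\sim R/(G\times\GL(F))$.
\end{lemma}

\begin{proof}
The skew-symmetric $m\times m$ matrices of corank at least $3$ have codimension $3$. So for general $A$ the entries of the vector $p$ of signed submaximal Pfaffians have no common zero in the plane. For such $A$, the theorem of Buchsbaum and Eisenbud \cite{B-E} says that
\[
0\to S(-2m)\xrightarrow{\ p\ }S(-m-1)^m\xrightarrow{\ A\ }S(-m+1)^m\xrightarrow{\ p^t\ }S
\]
is a minimal resolution of $S/(p)$, an Artinian Gorenstein algebra with socle in degree $2m-3=d$. By Macaulay's theorem \cite{I-K}, its ideal determines and is determined by the hyperplane $(p)_d\subset S^dE$. We obtain a map
\[
R\dashrightarrow\PP(S^dE^\vee)
\]
which is $G$-equivariant and $\GL(F)$-invariant.

Suppose that $A$ and $A'$ give the same ideal. After applying $\GL(F)$ we may assume that their Pfaffian vectors are proportional. Then $A'=AT$ for a constant matrix $T$, and $ATp=A'p=0$. By exactness $Tp$ is a multiple of $p$. The entries of $p$ are linearly independent, so $T$ is a scalar. Hence the fibres are $\GL(F)$-orbits. Finally
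\[
\dim R-m^2=2m^2-3m=\dim\PP(S^dE^\vee),
\]
so the map is dominant. It is therefore a birational quotient by $\GL(F)$.
\end{proof}

By the inclusion $S^2E\otimes\Lambda^2F\subset\Lambda^2(E\otimes F)$, each $A\in R$ is also a two-form on the space $\Hom(F,E^\vee)$, whose dimension $3m$ is odd. Write $F=E^\vee\oplus F_0$ with $\dim F_0=n$, and let $u:F\to E^\vee$ be the projection.

\begin{lemma}\label{lTwoForm}
The kernel of a general $A\in R$ is spanned by a surjection $F\to E^\vee$.
\end{lemma}

\begin{proof}
The kernel is never zero, so one example suffices. Let $(i,j)$ run through $(1,2),(2,3),(3,1)$, and write $E_{ij}=e_i\otimes x_j$. The tensor
\[
t_0=\sum e_ie_j\otimes(x_i\wedge x_j)
\]
corresponds to the two-form $\sum(E_{ii}\wedge E_{jj}+E_{ji}\wedge E_{ij})$. This has rank $8$ and is annihilated by $u$. Add the product of nondegenerate elements of $S^2E$ and $\Lambda^2F_0$. The sum has kernel $\CC u$.
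\end{proof}

\begin{theorem}\label{tOdd}
The space $C(d)$ is rational for $d=7,11,15,23$.
\end{theorem}

\begin{proof}
Here $n=2,4,6,10$.

\emph{The slice.} The surjections $F\to E^\vee$ form one orbit of $\GL(F)$. By Lemmas \ref{lPfaffian} and \ref{lTwoForm} we get $C(d)\sim R_u/\Gamma$, where $R_u$ is the linear space of those $A$ which $u$ annihilates, and $\Gamma\subset G\times\GL(F)$ is the stabilizer of $[u]$. An element of $\Gamma$ is given by
\[
h\in G,\qquad\lambda\in\CC^*,\qquad g\in\GL(F_0),\qquad\varphi\in\Hom(E^\vee,F_0)=E\otimes F_0 .
\]
It acts by $\lambda h$ on $F/F_0=E^\vee$ and by $g$ on $F_0$, and $\varphi$ is its off-diagonal block.

Contraction with $u$ respects the three summands of $R$ defined by $F=E^\vee\oplus F_0$. Since $S^2E\otimes\Lambda^2E^\vee=S^3E\oplus V(1,1)$, we find
\[
R_u=S^3E\ \oplus\ \bigl(V(2,1)\otimes F_0\bigr)\ \oplus\ \bigl(S^2E\otimes\Lambda^2F_0\bigr).
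\]
The last summand is $\Gamma$-stable. Let $Q$ be the quotient by it, with elements $(t,b)$. A unipotent element $\varphi$ acts on $Q$ by
\[
(t,b)\mapsto(t,\ b\pm(\iota_t\otimes\mathrm{id})\varphi),
\]
where $\iota_t:E\to V(2,1)$ contracts a vector with $t\in S^2E\otimes\Lambda^2E^\vee$. For $t=t_0$ the images of the $e_i$ are nonzero of distinct weights. So $\iota_t$ is injective for general $t$, and the cokernels form a $G$-linearized bundle $\mathcal{V}$ of rank $12$ on an open subset of $\PP(S^3E)$.

\emph{A Grassmann bundle.} Put $Z=\Grass(n,\mathcal{V})$. Send $(t,b)$ to $[t]$ together with the image of $b:F_0^\vee\to\mathcal{V}_t$. This map $Q\dashrightarrow Z$ is dominant, and its general fibres are the orbits of the subgroup $\{h=1\}$. Hence $Q/\Gamma\sim Z/\Gb$.

The action of $\Gb$ on $Z$ is almost free. Indeed, a general cubic $[t]$ has finite stabilizer. By the branching rule, a nontrivial element of it has eigenspaces of dimension at most $(15+6)/2<12$ on $V(2,1)$. So it is not a scalar on $\mathcal{V}_t$, and it moves a general point of $\Grass(n,\mathcal{V}_t)$.

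Let $N\subset\Gamma$ consist of the pairs of scalars $(\zeta,\pm\zeta^{-1})\in G\times\GL(F)$. It acts trivially on $R$. If an element of $\Gamma$ fixes a general $(t,b)$, then $h$ is central, and modulo $N$ we may assume $h=1$. Then $\lambda^2=1$, and modulo $N$ we may assume $\lambda=1$. As $b:F_0^\vee\to\mathcal{V}_t$ and $\iota_t$ are injective, we get $g=1$ and $\varphi=0$. So $\Gamma/N$ acts almost freely on $Q$. The no-name lemma for $R_u\to Q$ yields
\begin{equation}\label{fZ}
C(d)\sim Z/\Gb\times\PP^{3n(n-1)} .
\end{equation}

\emph{The cases $n=2,4,10$.} A central element $\zeta\in G$ acts by $\zeta$ on $\mathcal{V}$, and by $\zeta^n$ on the determinant $\mathcal{D}$ of the tautological subbundle of $Z$. As $n^2\equiv1\pmod 3$, the bundle $S^2E\otimes\mathcal{D}^{n}$ on $Z$ is $\Gb$-linearized. So is the bundle $\mathcal{V}\boxtimes\mathcal{O}(-1)$ on $P:=\PP(S^3E)\times\PP(S^2E)$. By Lemma \ref{lO2} the action on $P$ is almost free, and the no-name lemma gives
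\[
Z/\Gb\times\PP^5\sim\bigl(Z\times\PP(S^2E)\bigr)/\Gb\sim P/\Gb\times\Grass(n,12).
\]
This is rational, again by Lemma \ref{lO2}. Since $3n(n-1)\ge6$, we conclude by (\ref{fZ}).

\emph{The case $n=6$.} The group $\Gb$ acts freely on $P':=\PP(S^3E)\times Y$, and $P'/\Gb\sim\PP^9\times Y/\Gb$ is rational. The bundle $\Hom(E,\mathcal{V})$ on $P'$ is $\Gb$-linearized, so its invariant rational sections span a general fibre. Four suitable such sections give an equivariant isomorphism $E^{\oplus4}\simeq\mathcal{V}$ over an open subset of $P'$. Now $\Grass(6,E^{\oplus4})$ contains the $\Gb$-representation $\Hom(E^{\oplus2},E^{\oplus2})$ as an open subset. Lemma \ref{lCyclic} and the no-name lemma give
\[
Z/\Gb\times\PP^{10}\sim(Z\times Y)/\Gb\sim P'/\Gb\times\PP^{36}.
\]
Since $3n(n-1)=90$, we again conclude by (\ref{fZ}).
\end{proof}

\section{A covariant conic and a covariant line}

In this section $d\ge14$ is prime to $3$ and $V=S^dE$. A symmetric $4$-linear map on $V$ is determined by its values on $(p_0^d,\dots,p_3^d)$, $p_i\in E$. These values, its \emph{symbol}, can be any symmetric polynomial of degree $d$ in each $p_i$. Put
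\[
b_i=(-1)^i\det(p_0,\dots,\widehat{p_i},\dots,p_3),\qquad\beta=b_0b_1b_2b_3,\qquad y_i=b_ip_i ,
\]
so that $\sum y_i=0$. Up to sign, $\beta$ is the symbol of the Clebsch invariant, whose powers are also used in \cite{Shep} and \cite{BvB2}. Put
\[
z_i=y_0+y_i\quad(i=1,2,3),\qquad w_1=z_2\wedge z_3\in\Lambda^2E=E^\vee ,
\]
and define $w_2,w_3$ cyclically. A permutation of the $p_i$ fixes $\beta$, and it permutes the $y_i$ and multiplies them by its sign. So $\mathfrak{S}_4$ acts on the $z_i$, and in the same way on the $w_i$, through the group generated by cyclic permutations and $(z_1,z_2,z_3)\mapsto(-z_1,z_3,z_2)$. The following symbols are therefore symmetric, and define covariants $q$ and $\chi$ of degree $4$ on $V$:
\begin{align*}
d\equiv2\ (3):&\quad q=\beta^{\frac{d-2}3}\sum z_i^2,&\chi&=\beta^{\frac{d-5}3}\sum z_i^3\otimes w_i,\\
d\equiv1\ (3):&\quad q=\beta^{\frac{d-4}3}\sum w_i^2,&\chi&=\beta^{\frac{d-7}3}\sum_{\mathrm{cyc}}z_1(z_2^2-z_3^2)\otimes w_2w_3 .
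\end{align*}

A nondegenerate $q$ identifies $E$ with $E^\vee$ and defines Laplace operators $\Delta$ on the symmetric powers of both. We define a vector $h(q,\chi)\in E$, linear in $\chi$ and homogeneous in $q$. For $d\equiv 2$ it is the image of $(\Delta\otimes\mathrm{id})\chi$ under
\[
E\otimes E^\vee\simeq E\otimes E\to\Lambda^2E\simeq E .
\]
For $d\equiv1$ it is $(\Delta\otimes\Delta)\chi$.

Now put
\[
\ell=e_1+e_2+e_3,\qquad L=\ell^{d-3}S^3E,\qquad f_0=\ell^d+e_1^d+e_2^d+e_3^d,
\]
and $q_0=q(f_0)$. At $(\ell,e_1,e_2,e_3)$ we have $z_i=\ell-e_i$. So $q_0$ is nondegenerate, and up to scalars its scalar products are
\begin{equation}\label{fGram}
\langle e_i,e_j\rangle=\delta_{ij}-\tfrac14,\qquad\langle x_i,x_j\rangle=\delta_{ij}+1 .
\end{equation}
In particular $\ell$ is not isotropic.

\begin{lemma}\label{lLinear}
The covariants $q$ and $\chi$ are affine-linear on each coset of $L$.
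\end{lemma}

\begin{proof}
Let $\CC^*\subset\GL(E)$ scale $\ell$ and fix a complementary plane. The covariants are $\GL(E)$-equivariant maps to $T\otimes\det^{(4d-k)/3}$, where $T$ is one of
\[
S^2E,\qquad S^3E\otimes\Lambda^2E,\qquad S^2\Lambda^2E,\qquad S^3E\otimes S^2\Lambda^2E ,
\]
and $k=2,5,4,7$. The weights of $\CC^*$ on these targets are at most $(4d+8)/3$. Its weights on $V$ are nonnegative, and those on $L$ are at least $d-3$. Since $2(d-3)>(4d+8)/3$, the $4$-linear maps vanish whenever two arguments lie in $L$.
\end{proof}

\begin{lemma}\label{lSurjective}
The affine-linear map $f\mapsto\bigl(q(f),\,h(q_0,\chi(f))\bigr)$ from $f_0+L$ to $\CC^6\oplus E$ is surjective.
\end{lemma}

\begin{proof}
The symbols vanish when two arguments coincide. So the derivative of $q$ or $\chi$ at $f_0$ in the direction $p^d$ is $24$ times the sum of the values of the symbol on $p$ and three of $\ell,e_1,e_2,e_3$. The space $L$ is spanned by the derivatives of order $\le3$ of $p\mapsto p^d$ at $p=\ell$. If $\ell$ is among the three vectors, then $\beta$ vanishes to order $2$ at $p=\ell$. As $\beta^3$ divides the symbols, these terms do not contribute.

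We are left with the arguments $(p,e_1,e_2,e_3)$. For $p=\sum s_ie_i$ and $r_i=1/s_i$ we have
\[
\beta=-s_1s_2s_3,\qquad z_1=s_2e_2+s_3e_3,\qquad w_1=\beta\,(r_1x_1-r_2x_2-r_3x_3),
\]
and cyclically. We must show that the nine components of $q$ and $h(q_0,\chi)$, as functions of $s$, have linearly independent $3$-jets at $s=\one$. We may divide all nine by a power of $\beta$, and we ignore nonzero constant factors.

\emph{The case $d\equiv2$.} Divide by $\beta^{(d-2)/3}$. The components of $q$ become the six monomials $s_is_j$. Modulo quadratic forms in $s$, formula (\ref{fGram}) gives
\[
(\Delta\otimes\mathrm{id})\chi\equiv\sum_{\mathrm{cyc}}\frac{s_2s_3}{s_1}\bigl((2s_2-3s_3)e_2+(2s_3-3s_2)e_3\bigr)\otimes x_1 .
\]
As $x_1$ corresponds to $2e_1+e_2+e_3$, the coefficient of $e_2\wedge e_3$ in $h$ is congruent to
\[
\frac{5s_2s_3(s_2-s_3)}{s_1}+\frac{s_3s_1(6s_1-4s_3)}{s_2}+\frac{s_1s_2(4s_2-6s_1)}{s_3}.
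\]
For a cubic form $C$ one has $C(s_2,s_3)/s_1\equiv C(s_2-s_1,s_3-s_1)/s_1$. Put $u_1=s_2-s_3$, and define $u_2,u_3$ cyclically. After subtracting quadratic forms, the three components of $h$ thus vanish to order $3$ at $\one$, with leading terms proportional to
\begin{equation}\label{fCubics}
u_i^3-\kappa\,u_1u_2u_3\qquad(i=1,2,3),
\end{equation}
where $\kappa=7/2$.

\emph{The case $d\equiv1$.} Divide by $\beta^{(d+2)/3}$ and use the coordinates $r$. The components of $q$ become the six monomials $r_ir_j$. Formula (\ref{fGram}) gives
\begin{multline*}
h=r_1r_2r_3\sum_{\mathrm{cyc}}(r_1^2-r_2^2-r_3^2+r_2r_3)\Bigl(6s_1(s_3^2-s_2^2)\,e_1\\
+s_2(3s_3^2-9s_2^2+4s_1s_2+2s_2s_3)\,e_2-s_3(3s_2^2-9s_3^2+4s_1s_3+2s_2s_3)\,e_3\Bigr),
\end{multline*}
which is homogeneous of degree $2$ in $r$. For $r=(1,x,y)$, and modulo polynomials of degree $\le2$, the coefficient of $e_1$ is $3(\Phi(x,y)-\Phi(y,x))$ with
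\[
\Phi=3x/y-3x^3/y+6x^3y-5x^2y-2x^3 .
\]
At $(x,y)=(1+a,1+b)$ the cubic term of $\Phi(x,y)-\Phi(y,x)$ is
\[
a^3-b^3+28(a^2b-ab^2).
\]
So we obtain (\ref{fCubics}) again, now with $u_1=r_2-r_3$ etc.\ and $\kappa=31$.

In both cases $u_1+u_2+u_3=0$. Hence the $u_i^3$ are linearly independent with sum $3u_1u_2u_3$, and the cubics (\ref{fCubics}) are independent because $\kappa\ne1$. No nonzero quadratic form vanishes to order $3$ at $\one$. So the nine $3$-jets are independent.
\end{proof}

\begin{theorem}\label{tPrimeTo3}
The space $C(d)$ is rational for all $d\ge14$ prime to $3$.
\end{theorem}

\begin{proof}
Consider the open set of $[f]\in\PP(V)$ where $q(f)$ is nondegenerate and $h(q(f),\chi(f))$ is not isotropic. It maps equivariantly to the space $\Gb/H$ of pairs $([q],[\ell])$. The fibre $\Sigma$ over $([q_0],[\ell])$ is open in the locus defined by the seven equations
\[
q(f)\in\CC q_0,\qquad h(q_0,\chi(f))\in\CC\ell .
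\]
By Lemma \ref{lLinear} these are affine-linear on $f+L$. Let $\Sigma^0\subset\Sigma$ be the $H$-stable open subset where their linear part has rank $7$. It is nonempty by Lemma \ref{lSurjective}. So $\Gb\cdot\Sigma^0$ is open and dense in $\PP(V)$, and $C(d)\sim\Sigma^0/H$.

Since $\dim L=10$, projection from $L$ makes $\Sigma^0$ an open subset of the projectivization of an $H$-linearized bundle of rank $4$ over an open subset of $\PP(V/L)$. The weights $0,1,2$ occur in $V/L$. By Lemma \ref{lO2} and the no-name lemma,
\[
C(d)\sim\PP(V/L)/H\times\PP^3
\]
is rational.
\end{proof}

\section{The moduli spaces of plane curves}

\begin{theorem}\label{tMain}
The moduli space $C(d)$ of plane curves of degree $d$ is rational for every $d\notin\{6,8,18,24,48\}$.
\end{theorem}

\begin{proof}
By the main theorem of \cite{BvBK}, only the degrees (\ref{fList}) need to be considered. Theorem \ref{t12} covers $12$, Theorem \ref{tOdd} covers $7,11,15,23$, and Theorem \ref{tPrimeTo3} covers $14,16,20,26,32$.
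\end{proof}

\begin{remark}\label{rOpen}
One would like to have rationality for all $d$, and our arguments fall short of this. We have found no analogue of the pair $(U,W)$ of section 3 for the five remaining degrees. For even $d$ the Buchsbaum-Eisenbud matrix has linear entries, so the two-form of Lemma \ref{lTwoForm} is not available. The weight estimate in Lemma \ref{lLinear} fails for $d=8$. Finally, if $3$ divides $d$ there is no equivariant map $\PP(S^dE)\dashrightarrow\PP(E)$ as in section 5. Such a map would come from a nonzero covariant $S^dE\to E$, and the action of the centre of $G$ excludes this.
\end{remark}

\end{document}
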